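\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[When Balance Is Infeasible]{Treatment Effects When Covariate Balance Is Infeasible: Sharp Rates without Sparsity or a Propensity Score Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When a treatment group has fewer units than there are covariates, no weights can balance the covariates, and confidence intervals based on the maximum bias need not shrink. We determine how well a treatment effect can nevertheless be estimated. The outcome regression is linear and dense, the propensity score is arbitrary subject to overlap, and the covariates have an unknown distribution, with unrestricted covariance, under which quadratic forms concentrate. Suppose there are $n$ units, $\gamma n$ covariates, and a fraction $\pi$ of the units in the smaller group. The minimax error is of order $n^{-1/2}$ if $\gamma<\pi$, and no estimator is consistent if $\gamma>1$. In between, the minimax error is
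$n^{-1/2}R^{(1+o(1))\log n/\log\log n}$, where $R^2$ is the odds ratio of $\gamma$ to $\pi$. It is attained by rational extrapolation of the regularization path of a tailored loss function. Lastly, we show that in this range every weighting chosen without the outcomes is worse by a power of $n$.
\end{abstract}

\section{Introduction}

A standard way to remove confounding from an observational study is to weight each treatment group until its covariates resemble those of the target population. The weights can be obtained from a model for the propensity score (Rosenbaum and Rubin, 1983; Imai and Ratkovic, 2014) or by solving balance constraints (Hainmueller, 2012; Zubizarreta, 2015). Zhao (2019) showed that these are primal and dual forms of minimizing a loss function tailored to the estimand. Penalizing that loss gives inexact balance together with a bound on the bias. The bound yields a confidence interval that relies on a model for the outcome and on no model for the propensity score.

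This approach runs into difficulty with high-dimensional covariates. Once the dimension $d$ exceeds the size of a treatment group, some imbalance must remain. Zhao (2019) ends with the resulting dilemma. One can assume that the outcome regression is sparse, as in Athey, Imbens and Wager (2018), and risk undercoverage. Or one can allow for the maximum bias and accept an interval that may be too wide to use. Later work has avoided the dilemma by modeling the propensity score again. It is natural to ask what is possible when neither sparsity nor a propensity score model is assumed.

In this paper we answer this question when $d/n\to\gamma$. Consider the mean outcome under treatment, let $\pi$ be the probability of treatment, and put
\begin{equation}\label{eq:R}
R=\sqrt{\frac{\gamma(1-\pi)}{\pi(1-\gamma)}},\qquad \ell_n=\frac{\log n}{\log\log n}.
\end{equation}
There are three regimes.
\begin{center}
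\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
dimension & exact balance (signed weights) & minimax error\\ \hline
$\gamma<\pi$ & feasible & $n^{-1/2}$\\
$\pi<\gamma<1$ & infeasible & $n^{-1/2}R^{(1+o(1))\ell_n}$\\
$\gamma>1$ & infeasible & does not tend to zero\\ \hline
\end{tabular}
\end{center}
Since $R^{\ell_n}=n^{o(1)}$, the loss of exact balance costs less than any power of $n$. What limits the number of confounders we can adjust for is the size of the whole study, even if the treated are only a small fraction of it.

\subsection{A toy example}

Let $X=(1,Z)$ with $Z\sim\mathrm N(0,I_{d-1})$. Let the mean outcome under treatment be $\beta^TX$, so that the estimand is the intercept $e^T\beta$, where $e=(1,0,\dots,0)^T$. Take $\pi=0.2$ and $\gamma=0.5$, so $R=2$. Suppose first that treatment is in fact completely randomized, though the investigator does not know this. If $\mathbf X_1=(\one,\mathbf Z_1)$ holds the covariates of the treated, then
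\[
\min_W\|e-\mathbf X_1^TW\|^2=\frac1{1+\one^T(\mathbf Z_1\mathbf Z_1^T)^{-1}\one}\to1-\frac\pi\gamma
\]
in probability. So every weighting has maximum bias at least $\sqrt{0.6}\approx0.77$ in the limit, over $\|\beta\|\le1$.

The maximum is attained at a $\beta$ chosen after seeing the covariates. For a $\beta$ fixed in advance, the bias is more regular. We will see that, as the penalty varies, the penalized estimator traces out the function
\[
F(z)=e^T(\pi I+z\Delta)^{-1}\E[TXY],\qquad \Delta=\E[(T-\pi)XX^T],
\]
with error $n^{-1/2}$, but only in the complex disc $|z|<1/2$. The unadjusted mean is $F(0)$ and the estimand is $F(1)$. Under randomization $\Delta=0$ and $F$ is constant. If the propensity score depends on one unknown linear combination of $Z$, then $\Delta$ has rank at most two, and $F$ is a rational function of degree at most two. It can then be continued from the disc to $z=1$. The main point of this paper is that $\Delta$ is nearly of low rank for \emph{every} propensity score.

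\subsection{Related work and our contribution}

Conditionally on the covariates and treatments, weights that trade maximum bias against variance are nearly minimax (Donoho, 1994; Kallus, 2020; Armstrong and Koles\'ar, 2021). The toy example shows that this conditional risk need not vanish. Our guarantees are unconditional.

For $d$ proportional to $n$, Yadlowsky (2022) and Jiang et al.\ (2025) analyze regression and doubly robust estimators in dimensions where least squares can be fitted. The closest works beyond that range are Celentano and Wainwright (2023) and Chen, Liu and Mukherjee (2024). The former obtain consistency for Gaussian covariates with known covariance and a single-index propensity score. The latter obtain the rate $n^{-1/2}$ under generalized linear models for both nuisance functions, with extensions to some non-Gaussian designs and, for Gaussian designs with $d/n$ small enough, to unknown covariance. We allow any propensity score, non-Gaussian covariates and any covariance, and we prove a matching lower bound.

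Functionals of a single dense regression with unknown covariance are studied by Verzelen and Gassiat (2018), Kong and Valiant (2018) and, for a fixed linear functional with $d>n$, by Lu (2026). Kong and Valiant approximate the inverse covariance by polynomials, an idea that also underlies higher order influence functions (Robins et al., 2008). Applied to the treated group, such methods need restrictions on the eigenvalues of the covariance. Our result has a different source, namely the relation between the covariates of the treated and those of the whole sample. D'Amour et al.\ (2021) used a first-order relation of this kind to bound differences in means.

Our contribution has three parts.
\begin{itemize}
\item We construct an estimator, and an honest confidence interval, with error $n^{-1/2+o(1)}$ throughout $\pi<\gamma<1$. With a proportional number of additional covariate vectors, the same holds for every $\gamma$.
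\item We prove that its error is minimax, including the constant in the exponent of $R$. In particular, the rate $n^{-1/2}$ is lost exactly where exact balance is lost.
\item We prove that weights chosen without the outcomes, as recommended by Rubin (2008) and Zhao (2019), cannot attain this rate. They lose a power of $n$.
\end{itemize}
The proofs use several classical tools: leave-one-out analysis of resolvents (Bai and Silverstein, 2010), the small-ball method (Koltchinskii and Mendelson, 2015), linearized rational fitting (Levy, 1959), stable extrapolation of analytic functions (Demanet and Townsend, 2019), and Chebyshev polynomials in two-prior lower bounds (Wu and Yang, 2019).

Section 2 introduces the model and the balancing path. Section 3 constructs the estimator, and Section 4 gives the lower bounds and other estimands. Section 5 concludes. Technical proofs are in the Appendix.

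\section{Preliminaries on Balancing in High Dimensions}

\subsection{The model}

We observe $n$ i.i.d.\ copies of $(X,T,TY)$. Here $X\in\mathbb R^d$ has first coordinate $1$, $T\in\{0,1\}$ is the treatment, and $Y=Y(1)$ is the potential outcome under treatment. The propensity score is $p(X)=\P(T=1\mid X)$ and the estimand is $\mu=\E[Y]$. Average treatment effects are considered in Section 4.3. Fix $\pi\in(0,1)$ and $L<\infty$, and let $d/n\to\gamma\in(0,\infty)$.

\begin{assumption}
$T$ and $Y$ are independent given $X$, and $\E[Y\mid X]=\beta^TX$ for some $\beta$. Moreover $\Var(Y\mid X)\le L$ and $\E[TY^4]\le L$.
\end{assumption}

\begin{assumption}
$\P(T=1)=\pi$ and $\E[1/p(X)]\le L$.
\end{assumption}

\begin{assumption}
$\Sigma=\E[XX^T]$ is invertible, and $\Var(X^TBX)\le L\|\Sigma^{1/2}B\Sigma^{1/2}\|_F^2$ for every real symmetric matrix $B$.
\end{assumption}

Let $\mathcal P_n$ be the set of distributions satisfying these assumptions. Assumption 2 is the overlap condition that keeps the semiparametric variance bound finite. Assumption 3 holds when the nonconstant covariates are an invertible affine image of independent standardized variables with bounded fourth moments, or of an isotropic vector with bounded Poincar\'e constant. It does not restrict the eigenvalues of $\Sigma$. In the lower bounds, $L$ is at least a constant $L_0(\pi)$.

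The model and our estimator are invariant under invertible linear maps of $X$ that preserve its first coordinate. In the analysis we can therefore assume that $\Sigma=I$, and then $\E X=e$. Put
\[
A=\E[TXX^T],\qquad \Delta=A-\pi I,\qquad \xi=\E[TXY]=A\beta,
\]
so that $\mu=e^TA^{-1}\xi$. The next lemma contains all that we use about the propensity score.

\begin{lemma}\label{lem:HS}
For every distribution in $\mathcal P_n$, $\|\Delta\|_F\le\sqrt L/2$ and $A\succeq I/\{L(L+1)\}$.
\end{lemma}

\begin{proof}
We have $\|\Delta\|_F^2=\mathrm{Cov}(T,X^T\Delta X)\le\frac12\sqrt L\,\|\Delta\|_F$. For a unit vector $u$, Assumption 3 gives $\E(u^TX)^4\le L+1$. By the H\"older and Cauchy--Schwarz inequalities,
\[
(L+1)^{-1}\le(\E|u^TX|)^2\le\E[p(X)(u^TX)^2]\,\E[1/p(X)]\le L\,u^TAu.\qedhere
\]
\end{proof}

Thus the $j$th largest eigenvalue of $\Delta$ in absolute value is $O(j^{-1/2})$, whatever the dimension.

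\subsection{The balancing path}

Let $\mathbf X$ be the $n\times d$ covariate matrix, and let $\mathbf X_1$ and $\mathbf Y_1$ contain the covariates and outcomes of the $n_1$ treated units. Write $S=\mathbf X^T\mathbf X/n$, $S_1=\mathbf X_1^T\mathbf X_1/n$ and $\bar X=\mathbf X^T\one/n$. Let $H$ be the orthogonal projection onto the column space of $\mathbf X$, and let $H_1$ be its treated-by-treated block.

For the link $l(p)=1/p$, the tailored loss for $\mu$ is quadratic. With a penalty $\lambda>0$ it is
\[
\frac1n\sum_{i=1}^n\Big\{\frac12T_if_i^2-f_i+\frac\lambda2f_i^2\Big\},\qquad f_i=\theta^TX_i .
\]
The weights $W_i=f_i/n$ of the treated solve the dual problem, which minimizes $n\|W\|^2$ plus $\lambda^{-1}$ times the squared Mahalanobis imbalance. They give the estimator
\begin{equation}\label{eq:path}
\hat\mu(\lambda)=\bar X^T(S_1+\lambda S)^{-1}\mathbf X_1^T\mathbf Y_1/n=n^{-1}\one^T(H_1+\lambda I)^{-1}\mathbf Y_1 .
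\end{equation}
The last expression is defined for all nonreal $\lambda$ as well. We call it the \emph{balancing path}.

The two outer regimes are elementary.

\begin{proposition}\label{prop:outer}
If $\gamma<\pi$, the minimum-norm weights that balance $X$ exactly have error $O_P(n^{-1/2})$ uniformly over $\mathcal P_n$, and this order cannot be improved. If $d\ge n+2$, every estimator $\tilde\mu$ satisfies $\sup_{\mathcal P_n}\P(|\tilde\mu-\mu|\ge1-\pi)\ge1/2$.
\end{proposition}

From now on $\pi<\gamma<1$, so $R>1$.

\section{Extrapolating the balancing path}

\subsection{What the path estimates}

Put $\gamma_n=d/n$, $\alpha_0=\pi(1-\gamma_n)$ and $\alpha_1=\gamma_n(1-\pi)$, so that $\alpha_1/\alpha_0\to R^2$. We reparametrize the path by
\begin{equation}\label{eq:Fhat}
\lambda(z)=\frac{(1-z)(\alpha_0-\alpha_1z)}z,\qquad
\hat F(z)=\frac{1-\gamma_n+\gamma_nz}z\,\hat\mu(\lambda(z)).
\end{equation}
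Its population counterpart is $F(z)=e^T(\pi I+z\Delta)^{-1}\xi$, and $F(1)=\mu$.

\begin{proposition}\label{prop:path}
Let $\Gamma$ be a compact subset of $\{z:|z|<1/R,\ \Im z>0\}$. Then
\[
\max_{z\in\Gamma}|\hat F(z)-F(z)|=O_P(n^{-1/2})
\]
uniformly over $\mathcal P_n$.
\end{proposition}

In \eqref{eq:Fhat}, $\pi$ may be replaced by $n_1/n$. Since $\|(H_1+\lambda I)^{-1}\|\le1/|\Im\lambda|$, this changes $\hat F$ by $O_P(n^{-1/2})$ on $\Gamma$.

\subsection{Rational extrapolation}

It remains to pass from the disc of radius $1/R$ to the point $1$. The obstacle is that $F$ has poles at $-\pi$ divided by the eigenvalues of $\Delta$, and these are unknown. By Lemma \ref{lem:HS}, only a few of them are near the origin, so we let the data locate them.

For a small $\epsilon>0$, set
\[
\rho=\frac{1-\epsilon}R,\quad \Gamma=\{z:|z|=\rho,\ \Im z\ge\epsilon\rho\},\quad k=\lceil(1+\epsilon)\ell_n\rceil,\quad m=\Big\lceil\frac k{\log k}\Big\rceil .
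\]
Among real polynomials $N$ and $D$ with $\deg N\le k$, $\deg D\le m$ and $D(1)=1$, let $(\hat N,\hat D)$ minimize
\begin{equation}\label{eq:J}
J(N,D)=\max_\Gamma|N-\hat FD|+n^{-1/2}\max_\Gamma|D| .
\end{equation}
Our estimator is $\hat\mu=\hat N(1)$. This is a convex program in $O(\log n)$ variables, and it does not involve $L$.

\begin{theorem}\label{thm:upper}
For every $\delta>0$ there is an $\epsilon>0$, depending only on $\delta,\pi,\gamma$, such that
\[
\sup_{\mathcal P_n}\P\big(|\hat\mu-\mu|>n^{-1/2}R^{(1+\delta)\ell_n}\big)\to0 .
\]
\end{theorem}

Hence $\hat\mu\pm n^{-1/2}R^{(1+\delta)\ell_n}$ is an honest confidence interval: its coverage tends to one uniformly over $\mathcal P_n$. Unlike a maximum bias interval, it needs no estimate of the norm of $\beta$.

The rate has a simple explanation. After its nearest poles are removed, $F$ is approximated by a polynomial of degree $k$ with error about $k^{-k/2}$, which reaches $n^{-1/2}$ when $k\approx\ell_n$. Extrapolating such a polynomial from radius $1/R$ to $1$ multiplies the noise by $R^k$.

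The proof uses linearity of the outcome only in the identity $F(1)=\mu$. This identity also holds if $1/p(X)$ is linear in $X$, so the estimator is doubly robust in that sense.

\section{The Limits of Estimation and of Design}

\subsection{No estimator does better}

\begin{theorem}\label{thm:lower}
For every $\delta\in(0,1/2)$,
\[
\liminf_{n\to\infty}\ \inf_{\tilde\mu}\ \sup_{\mathcal P_n}\P\big(|\tilde\mu-\mu|>n^{-1/2}R^{(1-\delta)\ell_n}\big)\ge\frac12,
\]
where the infimum is over all estimators. If the model is restricted by $\inf_xp(x)\ge1/L$, the same holds with $(1/2-\delta)\ell_n$ in place of $(1-\delta)\ell_n$.
\end{theorem}

Applying the theorem to the midpoint of an interval shows that the length of the interval in Section 3.2 is optimal in the same sense. The distributions used in the proof are mild. The covariates are Gaussian within each group, the errors are Gaussian and homoscedastic, and $p(X)\to\pi$ in probability.

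\subsection{The price of not looking at the outcomes}

Call an estimator \emph{design-based} if it has the form $\sum_iT_iW_iY_i$, where the weights are arbitrary real functions of $(X_j,T_j)_{j\le n}$. This class contains inverse probability weighting with any propensity score fitted to the design, matching, and all tailored-loss and balancing weights. It also contains their augmentations by ridge or kernel ridge regression, when tuned without the outcomes. The estimator $\hat\mu$ is not in the class, because $\hat D$ depends on $\mathbf Y_1$. This is unavoidable.

\begin{theorem}\label{thm:design}
There is a $c>0$ such that, for all large $n$, every design-based estimator satisfies
\[
\sup_{\mathcal P_n}\P\Big(\Big|\sum_iT_iW_iY_i-\mu\Big|>n^{-1/2+c}\Big)\ge c .
\]
This remains true under the restriction $\inf_xp(x)\ge1/L$.
\end{theorem}

The reason is a confounder, hidden in an unknown direction, whose mean differs between the groups by about $n^{-1/4}$. The design carries too little information to determine the variance of this confounder in each group, and the right correction depends on those variances. The outcomes, being strongly correlated with the confounder, supply the missing information.

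\subsection{Treatment effects and additional covariates}

\begin{corollary}\label{cor:ate}
Suppose Assumptions 1 and 2 hold for both treatment groups, with separate coefficients $\beta$. Then the rates in Theorems \ref{thm:upper}--\ref{thm:design} hold for the average treatment effect with $\pi$ replaced by $\min(\pi,1-\pi)$. They hold for the average treatment effect on the treated with $\pi$ replaced by $1-\pi$. (The clauses about $\inf_xp(x)$ are omitted here.)
\end{corollary}

\begin{corollary}\label{cor:unlabeled}
Suppose we also observe $\lfloor\nu n\rfloor$ independent copies of $X$, and $\pi<\gamma<1+\nu$. Then for every $\delta>0$ there is an estimator satisfying the conclusion of Theorem \ref{thm:upper} with
\[
R^2=\frac{\gamma(1+\nu-\pi)}{\pi(1+\nu-\gamma)} .
\]
\end{corollary}

In particular, if the covariate distribution is known, the rate $n^{-1/2+o(1)}$ is attainable at every ratio $d/n$ with no model for the propensity score.

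\section{Discussion}

We have shown that the imbalance left by a high-dimensional design need not turn into bias. The information required to remove it is contained in the regularization path of the tailored loss, although no weighting fixed at the design stage can extract all of it.

The results have limits. They are asymptotic, and $R^{\ell_n}$ can be large at realistic sample sizes, so a practical interval would need a finer estimate of the error. The boundary cases $\gamma=\pi$ and $\gamma=1$ are not resolved. When the propensity score is bounded away from zero, the constant multiplying $\ell_n$ is only located between $1/2$ and $1$. We have not found the best exponent for design-based estimators. Finally, some condition like Assumption 3 is necessary: for indicators of a categorical covariate, Zeng et al.\ (2024) prove a lower bound of order $d/(n\log n)$ on the error.

\appendix
\section{Technical proofs}

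Constants $c,C>0$ do not depend on $n$ or on the distribution in $\mathcal P_n$, and all statements are for large $n$. For vectors, $\|\cdot\|$ is the Euclidean norm, and for matrices it is the operator norm.

\subsection{The smallest eigenvalue}

\begin{lemma}\label{lem:smin}
Let $X_1,\dots,X_n$ be i.i.d.\ and satisfy Assumption 3 with $\Sigma=I$. If $\limsup d/n<1$, there are $c_0,c>0$ such that $\P(\lambda_{\min}(S)<c_0)\le e^{-cn}$.
\end{lemma}

\begin{proof}
Let $S'$ be the second moment matrix of the first $n'=\lfloor(n+d)/2\rfloor$ observations. Then $d/n'\le\gamma'$ for some $\gamma'<1$, and $n-n'\ge cn$. Fix $t>0$ and put $G=(S'+tI)^{-1}$. Let $G_i$ be the same matrix with the $i$th term removed from $S'$, and put $\hat q=\tr G/n'$ and $q_i=X_i^TG_iX_i/n'$.

Since $|\tr G-\tr G_i|\le1/t$, the bounded differences inequality shows that $\hat q$ concentrates exponentially around its mean. With Assumption 3 this gives $\E|q_i-\E\hat q|\to0$. By the Sherman--Morrison formula,
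\[
\frac1{n'}\sum_{i\le n'}\frac{q_i}{1+q_i}=\frac{\tr(GS')}{n'}\le\gamma'.
\]
Hence $\limsup\E\hat q\le\gamma'/(1-\gamma')$. So $\tr G\le C_1n$ outside an event of exponentially small probability, where $C_1$ does not depend on $t$.

Condition on such a first subsample. Let $U$ be the set of unit vectors with $u^TS'u\le t$, so that $u^TG^{-1}u\le2t$ on $U$. Put $\phi(s)=\min(|s|,1)$. The Paley--Zygmund inequality gives $\E\phi(u^TX)\ge c_1>0$ for all unit $u$. By symmetrization and contraction, the average of $\phi(u^TX_i)$ over the remaining observations has expected maximal deviation over $U$ at most $4\{2t\tr G/(n-n')\}^{1/2}\le C\sqrt t$. Choose $t$ so that this is at most $c_1/4$. By bounded differences, the average is at least $c_1/2$ for all $u\in U$, outside an event of exponentially small probability. Then $u^TSu\ge c$ on $U$, while $u^TSu\ge tn'/n$ for unit vectors outside $U$.
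\end{proof}

\subsection{Proof of Proposition \ref{prop:path}}

Write $\gamma$ for $\gamma_n$, fix $z\in\Gamma$, and put $\lambda=\lambda(z)$. All bounds below are uniform on compact subsets of the open half-disc. We have
\[
\Im\lambda=(\alpha_1-\alpha_0/|z|^2)\Im z\le-c .
\]
Let $O_2(r)$ denote a random variable with $L^2$ norm at most $Cr$.

\emph{Step 1: leave-one-out identities.} Put $a_i=T_i+\lambda$ and $M=S_1+\lambda S=n^{-1}\sum_ia_iX_iX_i^T$. Let $G=M^{-1}$ if $\lambda_{\min}(S)\ge c_0$, and $G=0$ otherwise. Put $\hat\theta=G\mathbf X_1^T\mathbf Y_1/n$ and $\bar\mu=\bar X^T\hat\theta$. Define $G_i$, $\hat\theta_i$ and $\bar X_i$ in the same way after deleting the $i$th term from all sums, keeping the divisor $n$.

Let $\mathcal G_i$ be the event that the smallest eigenvalue of $S-X_iX_i^T/n$ is at least $c_0$. By Lemma \ref{lem:smin}, for a suitable $c_0$ its complement has exponentially small probability. On $\mathcal G_i$ we have $\bar\mu=\hat\mu(\lambda)$.

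Since $\|S^{1/2}M^{-1}S^{1/2}\|\le1/|\Im\lambda|$, the norms of $G$, $G\mathbf X^T/\sqrt n$ and $\mathbf XG\mathbf X^T/n$ are at most $C$. The same holds after deleting an observation. Hence $\|G_i\bar X_i\|\le C$, and $\|\hat\theta\|$, $\|\hat\theta_i\|$ and $\bar\mu$ are bounded in $L^4$. Define
\[
q_i=X_i^TG_iX_i/n,\qquad b_i=1-a_iX_i^TGX_i/n,\qquad r_i=T_iY_i-a_iX_i^T\hat\theta_i .
\]
Then $|b_i|\le C$. For any vector $u$ independent of $X_i$ we have $\E(|u^TX_i|^4\mid u)\le C\|u\|^4$, so $r_i$ is bounded in $L^4$. On $\mathcal G_i$, the Sherman--Morrison formula gives
\begin{equation}\label{eq:loo}
\begin{gathered}
b_i(1+a_iq_i)=1,\qquad G-G_i=-n^{-1}a_ib_iG_iX_iX_i^TG_i,\\
\hat\theta-\hat\theta_i=n^{-1}b_ir_iG_iX_i,\qquad T_iY_i-a_iX_i^T\hat\theta=b_ir_i .
\end{gathered}
\end{equation}
By the preceding bounds and H\"older's inequality, the complement of $\mathcal G_i$ contributes an exponentially small amount to each expectation below. We omit these terms.

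\emph{Step 2: the scalar equation.} Let $q=\E\tr G/n$. By \eqref{eq:loo}, $|\tr G-\tr G_i|\le C\|X_i\|^2/n=O_2(1)$. The Efron--Stein inequality therefore gives $\tr G_i/n=q+O_2(n^{-1/2})$. Assumption 3, applied to the real and imaginary parts of $G_i$, then gives $q_i=q+O_2(n^{-1/2})$. Hence $b_i(1+a_iq)=1+O_2(n^{-1/2})$. Both values of $T_i$ have probability bounded below and $|b_i|\le C$, so the numbers
\[
g_t=\{1+(t+\lambda)q\}^{-1},\qquad t=0,1,
\]
are bounded, and
\begin{equation}\label{eq:b}
b_i=g_{T_i}+O_2(n^{-1/2}).
\end{equation}
The identity $d=\tr(M^{-1}M)=\sum_i(1-b_i)$ now yields
\[
\pi g_1+(1-\pi)g_0=1-\gamma+O(n^{-1/2}).
\]
After clearing denominators, this is a quadratic equation in $q$ with leading coefficient $(1-\gamma)\lambda(1+\lambda)$, which is bounded away from zero. Without the error term it has the solution
\begin{equation}\label{eq:q}
q(z)=\frac{\gamma z}{(\alpha_0-\alpha_1z)(1-\gamma+\gamma z)},\quad\text{for which}\quad g_1=\frac{\alpha_0-\alpha_1z}\pi,\quad g_0=1-\gamma+\gamma z .
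\end{equation}
Since $\lambda(z^*)=\lambda(z)$ for $z^*=\alpha_0/(\alpha_1z)$, the number $q(z^*)$ is also a solution. Now
\[
\Im\frac1{q(z)}=-\Big\{\frac{\alpha_0(1-\gamma)}{\gamma|z|^2}+\alpha_1\Big\}\Im z ,
\]
so $\Im q(z)\ge c$ and $\Im q(z^*)\le-c$. On the other hand $\Im q\ge0$, because $\Im\lambda<0$. Therefore $q=q(z)+O(n^{-1/2})$, and $g_0,g_1$ equal their values in \eqref{eq:q} up to $O(n^{-1/2})$.

\emph{Step 3: the mean.} Let $\bar\theta=\E\hat\theta_i$. By \eqref{eq:loo}, the normal equations for $\hat\theta$ read $\sum_iX_ib_ir_i=0$. Take the inner product with a deterministic unit vector $u$, take expectations, and use \eqref{eq:b} and the $L^2$ bound on $r_iu^TX_i$. Since $\hat\theta_i$ is independent of the $i$th observation, we obtain
\begin{equation}\label{eq:normal}
\E[X_ig_{T_i}r_i]=g_1\xi-\{(1+\lambda)g_1A+\lambda g_0(I-A)\}\bar\theta=O(n^{-1/2})
\end{equation}
in Euclidean norm. At the values \eqref{eq:q}, the matrix in braces equals $\gamma(\pi I+z\Delta)/\{\pi q(z)\}$. Because $\Delta$ is real symmetric, $\|(\pi I+z\Delta)^{-1}\|\le|z|/(\pi\Im z)$. Also $\|\xi\|\le C$. Thus
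\[
\bar\theta=\frac z{1-\gamma+\gamma z}(\pi I+z\Delta)^{-1}\xi+O(n^{-1/2}).
\]
Next, $X_i^T\hat\theta=X_i^T\hat\theta_i+q_ib_ir_i$, and $q_ib_i=(1-b_i)/a_i=qg_{T_i}+O_2(n^{-1/2})$. Hence
\[
\E\bar\mu=\E[X_i^T\hat\theta]=e^T\bar\theta+q\,\E[g_{T_i}r_i]+O(n^{-1/2}).
\]
The middle term is $q$ times the first coordinate of \eqref{eq:normal}, so it is $O(n^{-1/2})$. We conclude that $z^{-1}(1-\gamma+\gamma z)\E\bar\mu=F(z)+O(n^{-1/2})$.

\emph{Step 4: the fluctuation.} By \eqref{eq:loo},
\[
\bar\mu-\bar X_i^T\hat\theta_i=n^{-1}\big(X_i^T\hat\theta_i+q_ib_ir_i+b_ir_i\bar X_i^TG_iX_i\big)=O_2(1/n),
\]
since $q_ib_i$ and $G_i\bar X_i$ are bounded. The Efron--Stein inequality gives $\Var(\bar\mu)\le C/n$.

Thus $z^{-1}(1-\gamma+\gamma z)\bar\mu-F(z)=O_2(n^{-1/2})$ on a compact neighborhood of $\Gamma$. This random function is analytic in $z$, because the truncation does not depend on $z$. By the mean value inequality, its squared maximum on $\Gamma$ is at most $C$ times the integral of its squared modulus over the neighborhood. Markov's inequality completes the proof. \qed

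\subsection{Proof of Theorem \ref{thm:upper}}

\emph{Step 1: a rational approximation to $F$.} Let $t_1,t_2,\dots$ be the eigenvalues of $\Delta/\pi$ in decreasing order of absolute value. By Lemma \ref{lem:HS}, $\sum_jt_j^2\le B^2$ and $1+t_j\ge c$, where $B=\sqrt L/(2\pi)$. The spectral theorem gives
\[
F(z)=\sum_j\frac{w_j}{1+zt_j},\qquad \sum_j|w_j|\le\|\xi\|/\pi\le C .
\]
Put
\[
D_*(z)=\prod_{j\le m}\frac{1+zt_j}{1+t_j},\qquad s=\frac{\sqrt m}{2B}.
\]
For $|z|\le s$ and $j>m$ we have $|zt_j|\le1/2$. Also $\prod_{j\le m}(1+|zt_j|)\le\exp(sB\sqrt m)=e^{m/2}$. So $D_*$ and $D_*F$ are analytic and bounded by $C^m$ on $|z|\le s$.

Let $N_*$ be the Taylor polynomial of $D_*F$ of degree $k$. By Cauchy's estimates,
\[
\max_{|z|\le1}|D_*F-N_*|\le C^ms^{-k}\le n^{-1/2},
\]
because $k\log s=\{(1+\epsilon)/2+o(1)\}\log n$ and $m=o(\log n)$. In particular $|N_*(1)-\mu|\le n^{-1/2}$.

\emph{Step 2: comparison on $\Gamma$.} By Proposition \ref{prop:path}, with probability tending to one uniformly over $\mathcal P_n$,
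\[
J(\hat N,\hat D)\le J(N_*,D_*)\le\Lambda n^{-1/2},\qquad \Lambda=C^m\log n=e^{o(\ell_n)} .
\]
Consider the real polynomial
\[
P=\hat ND_*-N_*\hat D=D_*(\hat N-\hat F\hat D)-\hat D(N_*-\hat FD_*).
\]
It has degree at most $K=k+m$, and $P(1)=\hat\mu-N_*(1)$. The two terms of \eqref{eq:J} show that $\max_\Gamma|P|\le2\Lambda^2n^{-1/2}$.

\emph{Step 3: extrapolation.} Let $\epsilon\le1/2$. The bound on $\Gamma$ also holds on its complex conjugate. The set $\Gamma$ contains the arc $\{|z|=\rho,\ \Im z\ge\rho/2\}$. So the Bernstein--Walsh inequality (Ransford, 1995) gives $|P|\le C_0^K\max_\Gamma|P|$ on the whole circle $|z|=\rho$, with $C_0$ an absolute constant.

The function $\log|P(z)(\rho/z)^K|$ is subharmonic outside this circle, including at infinity. Seen from $z=1$, the two gaps between $\Gamma$ and its conjugate have harmonic measure at most a multiple of $\epsilon$ that depends only on $R$. Hence
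\[
|P(1)|\le(Re^{C_R\epsilon})^K\max_\Gamma|P| ,
\]
where $C_R$ depends only on $R$. Since $K=(1+\epsilon+o(1))\ell_n$ and $R>1$, a small enough $\epsilon$ gives the result. \qed

\subsection{A family of Gaussian models}\label{sec:family}

The lower bounds use the following construction. Write $X=(1,Z)$ with $Z\in\mathbb R^{d-1}$, and let $f_0,f_1$ be the densities of $Z$ in the two groups.

\emph{Membership in the model.} Suppose $f_0$ and $f_1$ are Gaussian with precision matrices $\Omega_0$ and $\Omega_1$. Suppose that
\begin{equation}\label{eq:close}
\|\Omega_0^{-1/2}\Omega_1\Omega_0^{-1/2}-I\|_F\le1/4,
\end{equation}
and that the means are at most $1$ apart in the metric $\Omega_1$. Then Assumptions 2 and 3 hold for $L\ge L_0(\pi)$, and so does $\E[1/(1-p(X))]\le L$. Indeed, $\int f_0^2/f_1$ and $\int f_1^2/f_0$ are bounded by absolute constants, which gives overlap. In coordinates where $f_0$ is standard, the eigenvalues of $\Sigma$ are bounded above and away from zero. The form $X^TBX$ has variance at most $C\|B\|_F^2$ in each group, and its two group means differ by at most $C\|B\|_F$. This gives Assumption 3.

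\emph{Two reductions.} Let $\psi=\E[Y\mid T=0]$, so that $\mu=\E[TY]+(1-\pi)\psi$. An estimator $\tilde\mu$ yields the estimator $(\tilde\mu-n^{-1}\sum_iT_iY_i)/(1-\pi)$ of $\psi$, whose error is $(\tilde\mu-\mu)/(1-\pi)+O_P(n^{-1/2})$. So it suffices to bound the error for $\psi$ from below.

Next, take independent treated and control samples of sizes $\lceil\pi n+n^{2/3}\rceil$ and $\lceil(1-\pi)n+n^{2/3}\rceil$. By drawing the $T_i$ at random and filling in units from the two samples, we can simulate the original experiment with probability tending to one. It therefore suffices to consider fixed group sizes $n_1,n_0$ with $n_1/(n_0+n_1)\to\pi$, and we again write $n$ for their sum. Both reductions preserve design-based estimators, up to an independent randomization on which we condition.

\emph{The family.} Fix $\theta,u,w\in\mathbb R^K$ with $\theta_j>0$ and $\|\theta\|,\|u\|,\|w\|\le1/8$, where $K=o(n)$. Let $V=(v_1,\dots,v_K)$ be a $(d-1)\times K$ matrix. Relative to the standard Gaussian measure, let the treated $(Z,Y)$ and the control $Z$ have densities
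\begin{equation}\label{eq:family}
\frac1{\mathcal Z_1(V)}\exp\Big\{-\frac12\sum_j\big(\sqrt{1-\theta_j}\,v_j^Tz-u_j-w_jy\big)^2\Big\},\qquad
\frac1{\mathcal Z_0(V)}\exp\Big\{-\frac12\|V^Tz\|^2\Big\},
\end{equation}
where $\mathcal Z_1,\mathcal Z_0$ are normalizing constants. Give $Y$ the same conditional law given $Z$ in both groups. With $\Theta=\mathrm{diag}(\sqrt{1-\theta_j})$, this law is Gaussian with mean $w^T(\Theta V^TZ-u)/(1+\|w\|^2)$ and variance $1/(1+\|w\|^2)$. The controls have $\E Z=0$, so
\begin{equation}\label{eq:psi}
\psi=-\frac{u^Tw}{1+\|w\|^2}\qquad\text{for every }V .
\end{equation}
The precision matrices of $Z$ are
\[
\Omega_0=I+VV^T,\qquad \Omega_1=I+V\Theta\Big(I-\frac{ww^T}{1+\|w\|^2}\Big)\Theta V^T .
\]
Since $\|\Omega_0^{-1/2}V\|\le1$, the left side of \eqref{eq:close} is at most $\|\theta\|+\|w\|^2$. The treated $(Z,Y)$ has covariance at most $I$, and its mean has Mahalanobis length at most $\|u\|$. Thus every $V$ gives a distribution in $\mathcal P_n$.

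We also need a pointwise bound. Integrating out $y$ gives
\[
\frac{f_0(z)}{f_1(z)}\le\frac{\mathcal Z_1}{\mathcal Z_0}(1+\|w\|^2)^{1/2}\exp\Big\{\frac12\|\Theta V^Tz-u\|^2-\frac12\|V^Tz\|^2\Big\}.
\]
Here $\mathcal Z_0=\det(I+V^TV)^{-1/2}$ and $\mathcal Z_1\le\det(I+\Theta V^TV\Theta)^{-1/2}\le\mathcal Z_0/\det\Theta$. Maximizing over $V^Tz$, we get
\begin{equation}\label{eq:ratio}
\frac{f_0}{f_1}\le(1+\|w\|^2)^{1/2}\prod_j(1-\theta_j)^{-1/2}\exp\Big(\sum_j\frac{u_j^2}{2\theta_j}\Big).
\end{equation}

\emph{The prior.} Give $V$ the density proportional to $\mathcal Z_1(V)^{n_1}\mathcal Z_0(V)^{n_0}$. It is proper, because $\det(I+V^TV)^{-n/2}$ is integrable when $n>d+K$. This choice cancels the normalizing constants in the likelihood, so the integral over each $v_j$ is an ordinary least squares integral.

For the rest of the Appendix, $H$ is the projection onto the column space of the matrix $\mathbf Z$, without the intercept, and $H_1$ is its treated block. Define
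\[
B_t=I-(1-t)\mathbf Z_1(\mathbf Z^T\mathbf Z-t\mathbf Z_1^T\mathbf Z_1)^{-1}\mathbf Z_1^T=(I-H_1)(I-tH_1)^{-1},
\]
which is positive semidefinite for $0\le t<1$. Relative to the standard Gaussian measure, the marginal density of $(\mathbf Z,\mathbf Y_1)$ is proportional to
\begin{equation}\label{eq:marginal}
\prod_j\det(\mathbf Z^T\mathbf Z)^{-1/2}\det(I-\theta_jH_1)^{-1/2}\exp\Big\{-\frac12(u_j\one+w_j\mathbf Y_1)^TB_{\theta_j}(u_j\one+w_j\mathbf Y_1)\Big\}.
\end{equation}

\emph{The spectrum of $H_1$.} For any $\mathbf Z$ of full column rank, $H_1$ has at least $(d-1-n_0)_+$ eigenvalues equal to $1$. Set that many aside and call the rest nontrivial. We use the following known fact about the Jacobi ensemble (Wachter, 1980; Collins, 2005; Johnstone, 2008). If $H$ is a uniformly distributed projection and $\pi<\gamma<1$, the smallest and largest nontrivial eigenvalues of $H_1$ converge in probability to
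\[
x_\mp=\big\{\sqrt{\gamma(1-\pi)}\mp\sqrt{\pi(1-\gamma)}\big\}^2 .
\]
Note that $x_->0$ and $(x_++x_-)/(x_+-x_-)=(R+1/R)/2$.

The same limits hold under \eqref{eq:family}, uniformly in $V$, if $\|\theta\|,\|u\|,\|w\|\to0$. To see this, change coordinates so that the controls are standard Gaussian, which does not change $H$. Then $\mathbf Z$ differs by $o_P(\sqrt n)$ in operator norm from a standard Gaussian matrix, whose smallest singular value is of order $\sqrt n$. The two projections differ by $o_P(1)$ in operator norm, and Weyl's inequality applies.

\subsection{Proof of Theorem \ref{thm:lower}}

Compare the mixture \eqref{eq:marginal} with the mixture obtained by replacing $Y$ by $-Y$. The law of $\mathbf Z$ is the same under both. Put
\[
h(x)=(1-x)\sum_j\frac{u_jw_j}{1-\theta_jx},\qquad \Pi=I+\sum_jw_j^2B_{\theta_j}\succeq I .
\]
By \eqref{eq:marginal}, the two conditional laws of $\mathbf Y_1$ given $\mathbf Z$ are $\mathrm N(\mp\Pi^{-1}h(H_1)\one,\Pi^{-1})$. Their Kullback--Leibler divergence is at most $2n\|h(H_1)\|^2$. By \eqref{eq:psi}, the two values of $\psi$ are $\mp h(0)/(1+\|w\|^2)$. So we want $h$ to be small on the spectrum of $H_1$ and large at zero.

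Let $k=\lfloor(1-\delta/2)\ell_n\rfloor$, $K=k+1$, and $\theta_j=j\eta$ with $\eta=k^{-3/2}/\log k$. Then $\|\theta\|\to0$ and $\sum_j\theta_j=o(\sqrt k)$. For a small $\epsilon>0$, let $t(x)$ be the decreasing affine map from $[x_--\epsilon,x_++\epsilon]$ onto $[-1,1]$. Let $\mathcal T_k$ be the Chebyshev polynomial of degree $k$. By partial fractions,
\[
\frac{\mathcal T_k(t(x))}{\prod_j(1-\theta_jx)}=\sum_j\frac{\nu_j}{1-\theta_jx},\qquad
\nu_j=\frac{\theta_j^k\,\mathcal T_k(t(1/\theta_j))}{\prod_{i\ne j}(\theta_j-\theta_i)} .
\]
The numerator of $\nu_j$ has modulus at most $C^k$, and its denominator has modulus $\eta^k(j-1)!(k+1-j)!$. Hence $\sum_j|\nu_j|\le\{C/(k\eta)\}^k$.

Put $\kappa=n^{-1/2}e^{-\sqrt k}$, $w_j=\sqrt{\kappa|\nu_j|}$ and $u_j=\mathrm{sign}(\nu_j)w_j$. Then
\[
\|u\|^2=\|w\|^2\le n^{-1/2}(C\sqrt k\log k)^k=n^{-\delta/4+o(1)}\to0,
\]
so Section \ref{sec:family} applies, and
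\[
h(x)=\frac{\kappa(1-x)\mathcal T_k(t(x))}{\prod_j(1-\theta_jx)} .
\]
With probability tending to one, each eigenvalue of $H_1$ either equals $1$, where $h$ vanishes, or lies in $[x_--\epsilon,x_++\epsilon]\cap[0,1]$. On the latter set $|h|\le\kappa e^{o(\sqrt k)}=o(n^{-1/2})$. By Pinsker's inequality, the total variation distance between the two mixtures tends to zero.

On the other hand, $t(0)\to(R+1/R)/2$ as $\epsilon\to0$. So $h(0)\ge\kappa R_\epsilon^k/2$, where $R_\epsilon\to R$. For small $\epsilon$ this is of larger order than $n^{-1/2}R^{(1-\delta)\ell_n}$. Le Cam's testing argument proves the first assertion.

For the second, take $\eta=k^{-2}$ and $k=\lfloor(1-\delta)\ell_n/2\rfloor$. Then $\sum_j|\nu_j|\le(Ck)^k$, so $\|u\|^2=\|w\|^2\le n^{-\delta/2+o(1)}$. Also $\sum_j\theta_j\le1$ and $\sum_ju_j^2/\theta_j\to0$. By \eqref{eq:ratio}, $f_0/f_1$ is bounded by an absolute constant, so $p(x)\ge1/L$ for $L\ge L_0(\pi)$. The rest of the proof is unchanged. \qed

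\subsection{Proof of Theorem \ref{thm:design}}

Use the covariate distributions of \eqref{eq:family} and their prior, with $K=1$, $w=0$, $u=n^{-1/4}$ and $\theta\in\mathcal I=[1/16,1/8]$. Replace the outcome by
\[
Y=\sqrt{1-\theta}\,v^TZ-u+\varepsilon,\qquad \varepsilon\sim\mathrm N(0,1)\text{ independent}.
\]
These distributions belong to $\mathcal P_n$, they satisfy $p(x)\ge1/L$ by \eqref{eq:ratio}, and $\psi=-u$.

Given $\mathbf Z$, the vector $v$ is Gaussian and centered at the weighted least squares solution, so $\E[\mathbf Y_1\mid\mathbf Z]=-uB_\theta\one$. For weights $W=W(\mathbf Z)$, the error $W^T\mathbf Y_1-\psi$ is therefore conditionally Gaussian. Its variance is at least $\|W\|^2$, and its mean is $uf(\theta)$, where
\[
f(\theta)=1-W^T(I-H_1)(I-\theta H_1)^{-1}\one .
\]

\emph{Step 1: the design cannot identify $\theta$.} Let $Q_\theta$ be the marginal law of $\mathbf Z$. Let $Q$ have density proportional to $\det(\mathbf Z^T\mathbf Z)^{-1/2}$ relative to the standard Gaussian measure. Under $Q$, the projection $H$ is uniformly distributed. By \eqref{eq:marginal}, $dQ_\theta/dQ$ is proportional to $e^{-\varphi}$, where
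\[
\varphi=\tfrac12\log\det(I-\theta H_1)+\tfrac12u^2\one^TB_\theta\one .
\]
Since $u^2n=\sqrt n$, this is a $C\sqrt n$-Lipschitz function of $H$ in the Frobenius norm. Write $H$ as a Haar rotation of a fixed projection. A $\Lambda$-Lipschitz function on $SO(n)$ is sub-Gaussian about its mean with variance proxy $C\Lambda^2/n$ (Meckes, 2019, Chapter 5). Hence
\[
\E_Q[dQ/dQ_\theta]=\E_Qe^{\varphi}\,\E_Qe^{-\varphi}\le C .
\]
By Cauchy--Schwarz, every event $\mathcal A$ satisfies
\begin{equation}\label{eq:contig}
Q_\theta(\mathcal A)\ge Q(\mathcal A)^2/C,\qquad\theta\in\mathcal I .
\end{equation}

\emph{Step 2: no weights suit most values of $\theta$.} With $Q$-probability tending to one, the spectrum of $H_1$ lies in $[x_-/2,1]$. Fix such a design. Let $\mathcal D$ be the Riemann sphere with the closed $1/2$-neighborhood of $[1,2/x_-]$ removed. Then $f$ is analytic on $\mathcal D$, it is bounded there by $1+C\sqrt n\|W\|$, and $f(\infty)=1$.

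Let $\mathcal K\subset\mathcal I$ be compact with Lebesgue measure at least $|\mathcal I|/2$. Its harmonic measure at $\infty$ in $\mathcal D\setminus\mathcal K$ is at least a constant $\omega>0$ that does not depend on $\mathcal K$. Indeed, the Green potential in $\mathcal D$ of Lebesgue measure on $\mathcal K$ is at most $C$ everywhere and at least $c$ at $\infty$, and the maximum principle applies.

Fix $0<c_1<\omega/4$. Suppose that $\|W\|\le n^{-1/2+c_1}$ and that $u|f|\le n^{-1/2+c_1}$ on such a set $\mathcal K$. The two-constants theorem (Ransford, 1995) gives
\[
1=|f(\infty)|\le(n^{-1/4+c_1})^{\omega}(Cn^{c_1})^{1-\omega}\le Cn^{c_1-\omega/4},
\]
which is false for large $n$. So the event
\[
\mathcal A_\theta=\{\max(\|W\|,u|f(\theta)|)>n^{-1/2+c_1}\}
\]
occurs for at least half of the $\theta\in\mathcal I$, in Lebesgue measure.

\emph{Step 3: conclusion.} By Fubini's theorem, some $\theta\in\mathcal I$ has $Q(\mathcal A_\theta)\ge1/3$. By \eqref{eq:contig}, $Q_\theta(\mathcal A_\theta)\ge c$. On $\mathcal A_\theta$, the conditionally Gaussian error exceeds $n^{-1/2+c_1}/2$ in absolute value with probability at least $1/2$. The supremum over the model is at least the average over the prior, which proves the theorem. \qed

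\subsection{Proof of Proposition \ref{prop:outer}}

Let $\gamma<\pi$. The weights give $\bar X^T\hat\beta$, where $\hat\beta$ is the least squares estimator among the treated. The error is $(\bar X-e)^T\beta+\bar X^T(\hat\beta-\beta)$. The first term is $O_P(n^{-1/2})$, since $\|\beta\|\le C$ by Lemma \ref{lem:HS}. Given the design, the second has mean zero and variance at most $L\bar X^T(\mathbf X_1^T\mathbf X_1)^{-1}\bar X$.

The law of $X$ among the treated satisfies Assumption 3 with another constant, because $\Var(\,\cdot\mid T=1)\le\Var(\,\cdot\,)/\pi$ and $cI\preceq A\preceq I$. Lemma \ref{lem:smin} and $\E\|\bar X\|^2\le C$ then show that this variance is $O_P(1/n)$. The Gaussian location submodel shows that the order is optimal.

Now let $d\ge n+2$. Draw $v$ uniformly from the unit sphere of $\mathbb R^{d-1}$. Let $U\mid T\sim\mathrm N(T,1)$, and put
\[
Z=(I-vv^T)Z'+\eta Uv,\qquad Y=\pm(U-1),
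\]
with $Z'$ an independent standard Gaussian vector. For each $v$ and $\eta>0$ this distribution is in $\mathcal P_n$, by the criterion in Section \ref{sec:family}, and $\mu=\mp(1-\pi)$.

Given $\mathbf U=(U_i)$ and $(T_i)$, the law of $\mathbf Z$ is invariant under rotations on the right. It is therefore determined by the law of $\mathbf Z\mathbf Z^T=\mathbf W+\eta^2\mathbf U\mathbf U^T$, where $\mathbf W$ is Wishart with $d-2\ge n$ degrees of freedom. As $\mathbf W$ has a density, this law converges in total variation to that of $\mathbf W$ as $\eta\to0$. In the limit, $\mathbf Z$ is independent of the treatments and outcomes, and the observed outcomes are standard normal under both signs. The two mixtures are thus arbitrarily close in total variation, which proves the claim. \qed

\subsection{Proofs of Corollaries \ref{cor:ate} and \ref{cor:unlabeled}}

The average treatment effect is $\E Y(1)-\E Y(0)$. The effect on the treated is $\{\E Y^{\mathrm{obs}}-\E Y(0)\}/\pi$, where $Y^{\mathrm{obs}}$ is the observed outcome, and $\E Y^{\mathrm{obs}}$ is estimable at rate $n^{-1/2}$. The upper bounds follow from Theorem \ref{thm:upper} and Proposition \ref{prop:outer} for each group, since $R$ decreases in $\pi$. If $\gamma$ equals the share of the larger group, first discard a small random fraction of that group's outcomes. For the lower bounds, use the distributions above in the relevant group and set the other potential outcome to zero. These distributions satisfy Assumption 2 for both groups.

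For Corollary \ref{cor:unlabeled}, form $\lfloor(1+\nu)n-n^{2/3}\rfloor$ units. Take each independently from the study with probability $1/(1+\nu)$, and otherwise from the additional sample with $T=0$. With probability tending to one, neither source is exhausted. The result is an i.i.d.\ sample with propensity score $p/(1+\nu)$ and the same estimand. Apply Theorem \ref{thm:upper} with $\pi/(1+\nu)$, $\gamma/(1+\nu)$ and $(1+\nu)L$. \qed

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Armstrong, T. B. and Koles\'ar, M. (2021). Finite-sample optimal estimation and inference on average treatment effects under unconfoundedness. \emph{Econometrica} 89.

Athey, S., Imbens, G. W. and Wager, S. (2018). Approximate residual balancing: debiased inference of average treatment effects in high dimensions. \emph{J. R. Stat. Soc. B} 80.

Bai, Z. and Silverstein, J. W. (2010). \emph{Spectral Analysis of Large Dimensional Random Matrices}. Springer.

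Celentano, M. and Wainwright, M. J. (2023). Challenges of the inconsistency regime: novel debiasing methods for missing data models. arXiv:2309.01362.

Chen, X., Liu, L. and Mukherjee, R. (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv:2408.06103.

Collins, B. (2005). Product of random projections, Jacobi ensembles and universality problems arising from free probability. \emph{Probab. Theory Related Fields} 133.

D'Amour, A., Ding, P., Feller, A., Lei, L. and Sekhon, J. (2021). Overlap in observational studies with high-dimensional covariates. \emph{J. Econometrics} 221.

Demanet, L. and Townsend, A. (2019). Stable extrapolation of analytic functions. \emph{Found. Comput. Math.} 19.

Donoho, D. L. (1994). Statistical estimation and optimal recovery. \emph{Ann. Statist.} 22.

Hainmueller, J. (2012). Entropy balancing for causal effects. \emph{Political Analysis} 20.

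Imai, K. and Ratkovic, M. (2014). Covariate balancing propensity score. \emph{J. R. Stat. Soc. B} 76.

Jiang, K., Mukherjee, R., Sen, S. and Sur, P. (2025). A new central limit theorem for the augmented IPW estimator: variance inflation, cross-fit covariance and beyond. \emph{Ann. Statist.} 53.

Johnstone, I. M. (2008). Multivariate analysis and Jacobi ensembles: largest eigenvalue, Tracy--Widom limits and rates of convergence. \emph{Ann. Statist.} 36.

Kallus, N. (2020). Generalized optimal matching methods for causal inference. \emph{J. Mach. Learn. Res.} 21.

Koltchinskii, V. and Mendelson, S. (2015). Bounding the smallest singular value of a random matrix without concentration. \emph{Int. Math. Res. Not.}

Kong, W. and Valiant, G. (2018). Estimating learnability in the sublinear data regime. arXiv:1805.01626.

Levy, E. C. (1959). Complex-curve fitting. \emph{IRE Trans. Automat. Control} AC-4.

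Lu, J. (2026). Optimal linear functional estimation for proportionally high-dimensional linear models. arXiv:2610.06875.

Meckes, E. S. (2019). \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press.

Ransford, T. (1995). \emph{Potential Theory in the Complex Plane}. Cambridge University Press.

Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. \emph{IMS Collections} 2.

Rosenbaum, P. R. and Rubin, D. B. (1983). The central role of the propensity score in observational studies for causal effects. \emph{Biometrika} 70.

Rubin, D. B. (2008). For objective causal inference, design trumps analysis. \emph{Ann. Appl. Stat.} 2.

Verzelen, N. and Gassiat, E. (2018). Adaptive estimation of high-dimensional signal-to-noise ratios. \emph{Bernoulli} 24.

Wachter, K. W. (1980). The limiting empirical measure of multiple discriminant ratios. \emph{Ann. Statist.} 8.

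Wu, Y. and Yang, P. (2019). Chebyshev polynomials, moment matching, and optimal estimation of the unseen. \emph{Ann. Statist.} 47.

Yadlowsky, S. (2022). Explaining practical differences between treatment effect estimators with high dimensional asymptotics. arXiv preprint.

Zeng, Z., Balakrishnan, S., Han, Y. and Kennedy, E. H. (2024). Causal inference with high-dimensional discrete covariates. arXiv:2405.00118.

Zhao, Q. (2019). Covariate balancing propensity score by tailored loss functions. \emph{Ann. Statist.} 47. arXiv:1601.05890.

Zubizarreta, J. R. (2015). Stable weights that balance covariates for estimation with incomplete outcome data. \emph{J. Amer. Statist. Assoc.} 110.

\endgroup
\end{document}
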